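\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\title{The Chern character of the McKay correspondence for Hilbert schemes of points on a surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\age}{age} \DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sgn}{sgn} \DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hilb}{X^{[n]}}
\newcommand{\eu}{\mathsf{e}}
\newcommand{\ep}{\epsilon}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\br}[1]{[\![\,#1\,]\!]}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

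\begin{document}

\begin{abstract}
The Hilbert scheme of $n$ points on a surface is related to the symmetric group
in two ways: through sheaves, by the McKay correspondence, and through cycles,
by Nakajima's operators. For the affine plane, Boissi\`ere found the leading
term of the Chern character that compares the two. We give a closed formula for
the whole Chern character, in the Chow groups of any smooth quasi-projective
surface. The canonical class enters through the exponential of an operator built
from Bernoulli numbers. Compatibility with the topological filtration follows
for all surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth quasi-projective complex surface. The Hilbert scheme $\hilb$
is a crepant resolution of $X^n/S_n$, and there are two ways of reading its
geometry from the action of $S_n$ on $X^n$. Chow groups $A^*$ and Grothendieck
groups $K$ are taken with rational coefficients. Both readings start from the space
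$$
\Lambda^n_X:=\bigoplus_{\lambda\vdash n}A^*(X^{l(\lambda)})_{\Aut(\lambda)},
$$
where $l(\lambda)$ is the length of the partition $\lambda$ and we take
coinvariants under permutations of equal parts. Write $p_\lambda(\alpha)$ for the
class of $\alpha\in A^d(X^{l(\lambda)})$ and give it the degree
$d+\age(\lambda)$, where $\age(\lambda):=n-l(\lambda)$. For $X=\IC^2$ this is the
space $\Lambda^n$ of symmetric functions, with its basis of Newton functions.

\smallskip
\noindent\textbf{McKay correspondence.} The theorems of Bridgeland-King-Reid
\cite{BKR} and Haiman \cite{H} identify $K(\hilb)$ with $K_{S_n}(X^n)$. Taking
characters, one gets an isomorphism $\Theta:\Lambda^n_X\to K(\hilb)$.

\noindent\textbf{Dual McKay correspondence.} The strata of the Hilbert-Chow
morphism, or equivalently Nakajima's operators, give a graded isomorphism
$\Psi:\Lambda^n_X\to A^*(\hilb)$ (Nakajima \cite{N}, de Cataldo-Migliorini \cite{dCM}).

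\noindent\textbf{Chern character problem.} Compute the composition
$$
\Gamma:\Lambda^n_X\overset{\Theta}{\longrightarrow}K(\hilb)
\overset{ch}{\longrightarrow}A^*(\hilb)
\overset{\Psi^{-1}}{\longrightarrow}\Lambda^n_X.
$$

Ginzburg-Kaledin \cite[Problem 1.5]{GK} raised this question for linear
symplectic quotients. For $X=\IC^2$, Boissi\`ere \cite{B} proved that $\Gamma$ is
triangular with diagonal entries $(-1)^{\age(\lambda)}/\langle\lambda\rangle$,
where $\langle\lambda\rangle:=\prod_i\lambda_i$, and deduced that $\Theta$
respects the topological filtration. Still on the plane, Pandharipande-Tseng
\cite{PT}, building on \cite{OP}, expressed the torus-equivariant map by Jack and
Macdonald polynomials and related it to the quantum differential equation. On
other surfaces, the images of tautological objects were computed by Scala
\cite{Sc} and Krug \cite{Kr}. The comparison of ring structures is the subject of
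Fu-Tian \cite{FT} and Nesterov \cite{Ne}.

Here we compute every term of $\Gamma$, on every surface. In particular $X$ need
not be symplectic, and most of the work goes into the contribution of the
canonical class. The formula has three factors. Let $\ep_1,\ep_2$ be the Chern
roots of $\Omega_X$ and put
$$
\kappa:=\ep_1+\ep_2,\qquad \eu:=\ep_1\ep_2,\qquad
\sigma_k:=\prod_{i=1,2}\left(\frac{\sinh(k\ep_i/2)}{k\ep_i/2}\right)^{1/2}.
$$
The first factor is the diagonal operator
$$
R\,p_\lambda(\alpha):=\frac{(-1)^{\age(\lambda)}}{\langle\lambda\rangle}\,
p_\lambda\big(\alpha\cdot(\sigma_{\lambda_1}^{-1}\boxtimes
\sigma_{\lambda_2}^{-1}\boxtimes\cdots)\big).
$$
The second is the class $\omega:=\hA(\hilb)^{1/2}e^{\delta/2}$. Here $\delta$ is the
first Chern class of the tautological bundle $\cO^{[n]}$, and $\hA$ is the
multiplicative class of the series $(x/2)/\sinh(x/2)$, applied to the tangent
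bundle. For K3 surfaces, a shift by $\delta/2$ already occurs in the extended
Mukai lattice \cite{Be}.

For the third factor, take commuting variables $a_k$, set
$\varphi(z):=\sum_{k\neq0}a_kz^k$, and let $w_k(f)$ be the coefficient of $z^k$ in
$\int_0^{\varphi(z)}f(x)\,dx$. If $F$ is a power series in $x_1,\ldots,x_m$
depending on integers $k_1,\ldots,k_m$, put
$$
\br{F}:=\sum_{k_1+\cdots+k_m=0}(w_{k_1}\otimes\cdots\otimes w_{k_m})(F),
$$
where $w_{k_i}$ acts on the variable $x_i$. The coefficient of any monomial in
$\br F$ is a finite sum. Consider the power series
\begin{align*}
\beta(x)&:=\frac12\coth\frac x2-\frac1x=\sum_{j\geq1}\frac{B_{2j}}{(2j)!}x^{2j-1},\\
G(x,y)&:=\Big(\frac{\beta(x)}2+\frac1x\Big)\beta'(y)
+\Big(\beta'(x)-\frac1{x^2}\Big)\frac{\beta(x+y)-\beta(y)}3
-\frac{\beta'(x+y)+\beta'(y)}{3x}
\end{align*}
(the poles at $x=0$ cancel), and define
\begin{equation}\label{eq:H}
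H:=\frac\kappa4\br{\sgn(k_1)\,\beta(x_1-x_2)}
+\frac{\kappa^2}4\br{|k_1|\sgn(k_3)\,G(x_1-x_2,x_2-x_3)},
\end{equation}
with $\sgn(0)=0$. Replacing each monomial $\gamma\,a_{k_1}\cdots a_{k_m}$ by the
normally ordered product of Nakajima operators
$\fq_{k_1}\cdots\fq_{k_m}(\Delta_*\gamma)$ gives a nilpotent operator $\fq(H)$ on
$\Lambda^n_X$; see \S\ref{ss:Fock} for a direct definition. Our main result is
(\S\ref{ss:Chern}):

\begin{theorem}\label{th:main}
For every smooth quasi-projective surface $X$ and every $u\in\Lambda^n_X$,
$$
ch\,\Theta(u)=\hA(\hilb)^{-1/2}\,e^{-\delta/2}\cdot\Psi\big(e^{-\fq(H)}R\,u\big).
$$
\end{theorem}

\noindent It has the following consequences (\S\ref{ss:Conclusion}). The case
$X=\IC^2$ of the first two is due to Boissi\`ere.

\begin{theorem}\label{th:filtration}
Let $X$ be a smooth quasi-projective surface.
\begin{enumerate}
\item For homogeneous $\alpha$, $\Gamma(p_\lambda(\alpha))$ equals
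$\frac{(-1)^{\age(\lambda)}}{\langle\lambda\rangle}p_\lambda(\alpha)$ plus terms
of higher degree.
\item $\Theta$ maps the part of degree at least $d$ of $\Lambda^n_X$ onto the
subspace of $K(\hilb)$ spanned by sheaves supported in codimension at least $d$.
\item For $n\geq2$, the map $u\mapsto\omega\cdot ch\,\Theta(R^{-1}u)$ preserves
degrees if and only if $\kappa=0$ in $A^1(X)$. In that case it equals $\Psi$.
\end{enumerate}
\end{theorem}

The proof rests on a structure theorem for the operator $W$ defined by
\begin{equation}\label{eq:W}
W\Psi^{-1}\big(\omega\cdot ch\,\Theta(u)\big)=R\,u .
\end{equation}

\begin{theorem}\label{th:universal}
There is a series $\cH$ in the $a_k$, with coefficients in $\kappa\,\IQ[[\kappa,\eu]]$,
such that $W=e^{\fq(\cH)}$ on every smooth projective surface, equivariantly for
any torus action. It changes sign under $a_k\leftrightarrow a_{-k}$.
\end{theorem}

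\noindent This is proved in \S\ref{ss:Universal}. Without a torus action
$\kappa^3=\kappa\eu=0$, so it remains to find $\cH$ to second order in $\kappa$ at
$\eu=0$. We do so by comparing the classical limits of the operators diagonalized
by Macdonald polynomials and by Jack polynomials.

\section{Symmetric functions}

\subsection{Operators} (\cite{N})\label{ss:Fock}

For non-empty partitions $\lambda,\mu$ of the same weight write
$a_\mu a_{-\lambda}:=\prod a_{\mu_i}\prod a_{-\lambda_j}$. Given $\gamma\in A^*(X)$, set
$$
\fq(\gamma\,a_\mu a_{-\lambda})\,p_\nu(\alpha):=(-1)^{l(\lambda)}\langle\lambda\rangle
\sum_\iota p_{\mu\cup\nu'}\big(\Delta_*(\gamma\cdot\Delta_\iota^*\alpha)\big).
$$
The sum is over the injections $\iota$ with $\nu_{\iota(j)}=\lambda_j$ for all $j$, and
$\nu'$ consists of the other parts of $\nu$. The maps $\Delta_\iota$ and $\Delta$ are
defined on $X\times X^{l(\nu')}$. They embed the first factor diagonally, in the
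factors indexed by $\iota$ and by $\mu$ respectively, and $\gamma$ is pulled back
from that first factor. This operator raises degrees by
$\deg\gamma+l(\lambda)+l(\mu)-2$.

Let $(\IC^*)^2$ act on $\IC^2$, the coordinate functions $y_1,y_2$ having weights
$\ep_1,\ep_2$. Equivariant Chow groups will always be completed with respect to the
degree. Then $\Lambda^n_{\IC^2}$ becomes $\Lambda^n\otimes\IQ[[\ep_1,\ep_2]]$, and
$\fq(F)=\eu^{-1}{:}F{:}$, where ${:}F{:}$ is obtained by the substitution
$$
a_k\mapsto\eu\,p_k,\qquad a_{-k}\mapsto-k\,\partial/\partial p_k\qquad(k>0),
$$
with derivatives on the right. Every weight-preserving operator is ${:}F{:}$ for a
unique series $F$ in the monomials $1$ and $a_\mu a_{-\lambda}$, $|\lambda|=|\mu|$, with
coefficients in the field of fractions. We call $F$ its \emph{symbol}. For the
scalar product
$$
(p_\lambda,p_\mu):=\delta_{\lambda,\mu}(-1)^{\age(\lambda)}z_\lambda\,\eu^{-l(\lambda)},
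\qquad z_\lambda:=\langle\lambda\rangle\,|\Aut(\lambda)|,
$$
taking adjoints exchanges $a_k$ and $a_{-k}$ in the symbol. Symbols are called
\emph{even} or \emph{odd} with respect to this exchange.

\subsection{Poisson brackets}\text{}\label{ss:Poisson}

If two symbols have no pole along $\ep_1=0$, then modulo $\ep_1$ the symbol of the
product of the operators is the product of the symbols. Likewise, the symbol of
$\eu^{-1}$ times their commutator is the Poisson bracket given by
$\{a_k,a_l\}=k\delta_{k+l,0}$.

It will be useful to add a central variable $a_0$ as the constant term of
$\varphi$, and to define $w_k$ and $\br{\cdot}$ by the same formulas as before. We
write $\oint$ for the constant term in $z$, and $D$, $|D|$ for the operators
multiplying $z^k$ by $k$ and $|k|$. The derivative $\partial w_k(f)/\partial a_j$ is the
coefficient of $z^{k-j}$ in $f(\varphi)$. Hence $\{w_k(f),w_l(g)\}$ is the
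coefficient of $z^{k+l}$ in $kf(\varphi)g(\varphi)-g(\varphi)Df(\varphi)$, that is,
\begin{equation}\label{eq:bracket}
\{w_k(f),w_l(g)\}=w_{k+l}(kfg'-lf'g)+k\delta_{k+l,0}f(0)g(0).
\end{equation}
A symbol is \emph{local} if it has the form $\oint h(\varphi)(D\varphi)^2$ with
$h\in\IQ[[x]]$. Since $\sum_kkw_k(f)z^k=f(\varphi)D\varphi$, the symbol $\br{k_1k_2F}$
is local whenever $F$ is a power series independent of the $k_i$.

\subsection{Macdonald and Jack polynomials} (\cite{M,GHT})\label{ss:Macdonald}

Put $q_i:=e^{\ep_i}$, so that $(1-q_1^k)(1-q_2^k)=k^2\eu\,\sigma_k^2e^{k\kappa/2}$.
The cells of $\lambda\vdash n$ are the pairs $(i,j)$ with $i\geq0$ and $0\leq j<\lambda_{i+1}$, and
the \emph{content} of a cell is $j\ep_1+i\ep_2$. Let $\delta_\lambda$ be the sum of the
contents. A cell with arm $\mathsf a$ and leg $\mathsf l$ gives the two weights
$(\mathsf a+1)\ep_1-\mathsf l\ep_2$ and $(\mathsf l+1)\ep_2-\mathsf a\ep_1$. The letter
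$\tau$ runs over these $2n$ weights, whose sum is $n\kappa$.

Let $\tH_\lambda$ be the modified Macdonald polynomial, and $J_\lambda$,
$J^{(\alpha)}_\lambda$ the integral forms of the Macdonald and Jack polynomials. Set
\begin{align*}
M_\lambda&:=\tH_\lambda(q_1,q_2)\big[p_k\mapsto(-1)^{k-1}k\,\eu\,\sigma_kp_k\big],\\
j_\lambda&:=(-\ep_2)^nJ_\lambda^{(-\ep_1/\ep_2)}\big[p_k\mapsto-\ep_1p_k\big].
\end{align*}
By the definition of $\tH_\lambda$, up to a scalar factor with constant term $1$,
$M_\lambda$ is
\begin{equation}\label{eq:MJ}
J_\lambda(q_1,q_2^{-1})\Big[p_k\mapsto(-1)^{k-1}\frac{q_1^k-1}{k\sigma_k}\,p_k\Big].
\end{equation}
Since $(1-t)^{-n}J_\lambda(t^\alpha,t)\to J_\lambda^{(\alpha)}$ as $t\to1$
\cite[VI.10]{M}, the part of lowest degree of $M_\lambda$ is $j_\lambda$, of degree $2n$.
At $\kappa=0$ both are multiples of the Schur function $s_\lambda[p_k\mapsto-\ep_1p_k]$.

The $\tH_\lambda$ are orthogonal, with square $e^{\delta_\lambda}\prod_\tau(1-e^\tau)$,
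for the scalar product in which the $p_\mu$ are orthogonal with square
$(-1)^{\age(\mu)}z_\mu\prod_i(1-q_1^{\mu_i})(1-q_2^{\mu_i})$ \cite{GHT}. In our notation,
\begin{equation}\label{eq:norm}
(M_\lambda,M_\mu)=\delta_{\lambda,\mu}\,e^{\delta_\lambda}\prod_\tau2\sinh\frac\tau2,
\qquad (j_\lambda,j_\mu)=\delta_{\lambda,\mu}\prod_\tau\tau .
\end{equation}

We also need the free field form of the Macdonald operators, due to Shiraishi
\cite{Sh}; we quote it from \cite[Theorem 1.4]{Ko}. Let
$$
\eta(z):=\exp\Big(\sum_{k>0}\frac{1-q_2^k}kp_kz^k\Big)
\exp\Big(-\sum_{k>0}(1-q_1^k)z^{-k}\frac{\partial}{\partial p_k}\Big).
$$
Then the constant term of
$\frac1{d!}\det\big((1-q_2z_j/z_i)^{-1}\big)\,{:}\eta(z_1)\cdots\eta(z_d){:}$ acts on
$J_\lambda(q_1,q_2^{-1})$ by the $d$-th elementary symmetric function of the
$q_1^{\lambda_i}q_2^{i-1}$, $i\geq1$. Here everything is expanded in powers of $q_2$ and
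then summed to rational functions. The generating series of these constant terms
is a Fredholm determinant. After the substitution in \eqref{eq:MJ} and the change
$z\mapsto-e^{-\kappa/4}z$, the statement reads as follows.

\begin{proposition}[Shiraishi]\label{prop:Shiraishi}
Let $\psi:=a_0+\sum_{k\neq0}e^{|k|\kappa/4}\sigma_ka_kz^k$, write
$e^\psi=\sum\eta_kz^k$, and let $L:=(\eta_{i-j}q_2^j)_{i,j\geq0}$. Then
$$
{:}\det(1-vL){:}\;M_\lambda=\prod_{i\geq1}\big(1-ve^{a_0}q_1^{\lambda_i}q_2^{i-1}\big)M_\lambda .
$$
\end{proposition}

\section{Hilbert schemes on a surface}

\subsection{Hilbert scheme of points} (\cite{dCM,N})

For $\lambda\vdash n$, let $Z_\lambda\subset\hilb\times X^{l(\lambda)}$ be the reduced locus
of the $(\xi,o_1,o_2,\ldots)$ such that the cycle of $\xi$ is $\sum\lambda_io_i$. It has
dimension $n+l(\lambda)$ and is proper over both factors. By definition,
$\Psi(p_\lambda(\alpha))$ is the image of $\alpha$ under the correspondence $[Z_\lambda]$.
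The map $\Psi$ is bijective by \cite{dCM}.

\subsection{Hilbert scheme of regular orbits} (\cite{BKR,H,Sc})

The variety $Z:=Z_{(1^n)}$ is flat over $\hilb$, and the Fourier-Mukai transform with
kernel $\cO_Z$ induces an isomorphism $\Upsilon:K(\hilb)\to K_{S_n}(X^n)$. A permutation
$g_\mu$ of cycle type $\mu$ has fixed locus $X^{l(\mu)}$. Write $\tr(g_\mu|-)$ for the sum
of the eigensheaves of $g_\mu$, weighted by their eigenvalues. The character map
$$
\Phi:K_{S_n}(X^n)\to\Lambda^n_X,\qquad
F\mapsto\sum_{\mu\vdash n}z_\mu^{-1}p_\mu\big(ch\,\tr(g_\mu\,|\,F|_{X^{l(\mu)}})\big)
$$
is an isomorphism (Vistoli \cite{Vi}), and $\Theta:=(\Phi\Upsilon)^{-1}$. For $X=\IC^2$ these
are the conventions of \cite{B}.

Put $\cK_\mu:=\sum_i(-1)^i\tr\big(g_\mu\,|\,\Tor_i(\cO_Z,\cO_{\hilb\times X^{l(\mu)}})\big)$.
By base change and Grothendieck-Riemann-Roch, the component of $R^{-1}W$ from $\lambda$
to $\mu$ is given by the correspondence
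\begin{equation}\label{eq:kernel}
z_\mu^{-1}\,pr_*\big([Z_\lambda]\cdot\omega^{-1}\cdot td(\hilb)\cdot ch\,\cK_\mu\big)
\in A^*(X^{l(\lambda)}\times X^{l(\mu)})
\end{equation}
when $X$ is projective, where $pr$ forgets the middle factor of
$X^{l(\lambda)}\times\hilb\times X^{l(\mu)}$. The same formula defines $W$ equivariantly.
All our constructions commute with restriction to open subsets of $X$.

\subsection{Torus actions} (\cite{H,LQW,PT})\label{ss:Torus}

Take $X=\IC^2$ with its torus. The fixed points of $\hilb$ are the subschemes
$\xi_\lambda$ with monomial basis $y_1^jy_2^i$, where $(i,j)$ runs over the cells of
$\lambda$. We use three known facts:
\begin{itemize}
\item the cotangent weights at $\xi_\lambda$ are the weights $\tau$;
\item $[\xi_\lambda]=\Psi(j_\lambda)$ (Nakajima, Vasserot, Li-Qin-Wang \cite{LQW}; see
\cite[\S1.2]{PT} for this normalization);
\item the bigraded Frobenius character of the fibre of $\cO_Z$ over $\xi_\lambda$ is
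$\tH_\lambda(q_1,q_2)$ (Haiman \cite{H}).
\end{itemize}

\begin{proposition}\label{prop:plane}
On the equivariant plane, $W$ is an isometry sending each $j_\lambda$ to a multiple of
$M_\lambda$. The operator $W-1$ strictly raises degrees and vanishes at $\kappa=0$.
\end{proposition}

\begin{proof}
The Koszul complex of the origin of $\IC^{2n}$ multiplies $p_k$ by
$(1-q_1^k)(1-q_2^k)$. So $R\Phi\Upsilon(\cO_{\xi_\lambda})=e^{n\kappa/2}M_\lambda$, where
$\cO_{\xi_\lambda}$ is the skyscraper sheaf. On the other hand
$ch\,\cO_{\xi_\lambda}=[\xi_\lambda]\prod_\tau(e^\tau-1)/\tau$. Hence
$$
W(\nu_\lambda j_\lambda)=M_\lambda,\qquad
\nu_\lambda:=e^{\delta_\lambda/2}\prod_\tau\Big(\frac{\sinh(\tau/2)}{\tau/2}\Big)^{1/2}.
$$
By \eqref{eq:norm}, $W$ is an isometry. Taking parts of lowest degree shows that $W-1$
raises degrees. At $\kappa=0$ the vectors $\nu_\lambda j_\lambda$ and $M_\lambda$ are
proportional, with the same non-zero square and the same leading term, so they are equal.
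\end{proof}

By a \emph{test surface} we mean a disjoint union of projective planes, each with its
own two-dimensional torus. After localization, $\bigoplus_n\Lambda^n_X$ is then the tensor
product of the spaces attached to the affine charts centred at the fixed points of $X$.
An operator $\fq(F)$ is the sum of its actions on the factors. The operator $W$ is the
tensor product of its actions on the factors. Indeed, a fixed subscheme $\xi$ is a
disjoint union of subschemes supported at fixed points, and $\Psi^{-1}[\xi]$, the tangent
and tautological spaces at $\xi$, and the character of $\Upsilon(\cO_\xi)$ decompose accordingly.

\section{Structure of the correspondence}

\subsection{Natural sheaves}\text{}

Universal formulas for tautological integrals go back to Ellingsrud-G\"ottsche-Lehn
\cite{EGL}, and Voisin \cite{Vo} studies universally defined cycles on powers of a
surface. We need a statement of this kind for the sheaf $\cO_Z$, and prove it directly.

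Let $X$ range over all complex manifolds of dimension $2$, with $\hilb$ the Douady space,
and let $Y_X$ denote either $X^N$ or $\hilb\times X^N$. A holomorphic family of open
embeddings $f:B\times X'\to X$, over a manifold $B$, induces a submersion
$f_Y:B\times Y_{X'}\to Y_X$. A \emph{natural sheaf} consists of coherent sheaves $\cF_X$ on
the $Y_X$ and isomorphisms $f_Y^*\cF_X\cong pr^*\cF_{X'}$, compatible with composition and
with change of $B$.

Since $f_Y$ is flat, kernels, cokernels and $\Tor$ sheaves of natural sheaves are natural.
Suppose that a natural sheaf on $\hilb\times X^N$ is supported on the locus where $\xi$ has
its support among the $N$ points. Then its higher direct images on $X^N$ are natural, by
flat base change. On a projective surface with a torus action, natural sheaves are
algebraic and equivariant, by GAGA.

For a set partition $\pi$ of $\{1,\ldots,N\}$, let $\Delta_\pi:X^\pi\to X^N$ be the
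corresponding diagonal. A class on $X^N$, defined for all projective surfaces with a
torus action, is \emph{universal} if it equals $\sum_\pi\Delta_{\pi*}f_\pi$. Here the $f_\pi$
are power series, independent of $X$, in the classes $\kappa,\eu$ of the factors of $X^\pi$.

\begin{lemma}\label{lem:natural}
The Chern character of a natural sheaf $\cF$ on $X^N$ is universal.
\end{lemma}

\begin{proof}
Two points of $X^N$ and $X'^N$ with the same pattern of equal coordinates have
neighbourhoods that are identified by open embeddings of a union of balls. So $\cF$ has
only finitely many local models, and on the set $U$ of distinct points it is locally
free, of a rank $d$ independent of $X$. We argue by induction on $N$, and then on $d$.

If $d=0$, a fixed power of the product of the ideals of the diagonals $o_i=o_j$ kills $\cF$.
Multiplying by these ideals one at a time filters $\cF$ by natural sheaves whose
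quotients are natural sheaves on copies of $X^{N-1}$. We conclude by induction and
Grothendieck-Riemann-Roch.

Let $d>0$. Take for $X$ the union of $N$ copies of $\IC^2$, and let $V$ be the fibre of $\cF$
at the point formed by the $N$ origins. The $N$-tuples $g$ of germs of automorphisms of
$(\IC^2,0)$ act on $V$. The subgroup $GL_2^N$ acts holomorphically, hence algebraically.
Decompose $V$ into weight spaces for the scalars $s\in\IC^*$. The family of germs
$s^{-1}gs$ extends holomorphically to $s=0$, with value the differential $dg$. On $V$,
this conjugation multiplies the block of $g$ from weight $i$ to weight $j$ by $s^{i-j}$.
That block therefore vanishes for $i<j$, and equals the block of $dg$ for $i=j$. So the
projection of $V$ onto its highest weight space $V'$ is equivariant, if $g$ acts on $V'$
through $dg$.

We obtain a natural surjection $\cF|_U\to\mathcal V'|_U$, where $\mathcal V'$ is the bundle
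on $X^N$ associated with $V'$ and the tangent bundles of the factors. The complement of $U$
has codimension at least $2$, so by Hartogs' theorem this map extends to $X^N$. The kernel of
the extension has rank less than $d$, its cokernel has rank $0$, and $ch\,\mathcal V'$ is universal.
\end{proof}

On the test surface with $N$ components, choose a fixed point in each component. Let
$o_\pi\in X^N$ be the point whose coordinates in the $i$-th block of $\pi$ all equal the
$i$-th chosen point.

\begin{lemma}\label{lem:test}
Let $\mathcal P$ be a family of set partitions stable under refinement. If
$\sum_\pi\Delta_{\pi*}f_\pi$ restricts to zero at $o_\pi$ for every $\pi\in\mathcal P$, then
$f_\pi=0$ for every $\pi\in\mathcal P$.
\end{lemma}

\begin{proof}
Otherwise take a finest $\pi\in\mathcal P$ with $f_\pi\neq0$. Only refinements of $\pi$
contribute at $o_\pi$. The restriction is thus $f_\pi$, evaluated at algebraically
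independent weights, times a non-zero Euler class.
\end{proof}

\subsection{The universal series}\text{}\label{ss:Universal}

\begin{proof}[Proof of Theorem \ref{th:universal}]
We first show that \eqref{eq:kernel} is universal. It suffices to do so up to any given
degree. Up to that degree, $\omega^{-1}$ is a fixed linear combination of Chern characters
of tensor bundles built from the tangent bundle and $\cO^{[n]}$. The class $[Z_\lambda]$ is the
lowest component of $ch\,\cO_{Z_\lambda}$, and is extracted by a fixed polynomial in the
second Adams operation. This operation sends a sheaf $\cF$ to the trace of the transposition
on $\sum(-1)^i\Tor_i(\cF,\cF)$, so it preserves the span of the natural sheaves supported on
$Z_\lambda$. Finally $\cK_\mu$ is a combination of natural sheaves. By
Grothendieck-Riemann-Roch, \eqref{eq:kernel} is then a combination of Chern characters of
higher direct images of natural sheaves, and Lemma \ref{lem:natural} applies. As
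\eqref{eq:kernel} is a rational class, the $f_\pi$ may be taken with rational coefficients.

We average all correspondences over $\Aut(\lambda)\times\Aut(\mu)$. On a test surface their
restrictions to the fixed points are then, up to non-zero factors, the matrix entries of the
operators they define. Call $\pi$ \emph{balanced} if, in each block, the parts of $\lambda$
and the parts of $\mu$ have the same sum. By \S\ref{ss:Torus}, $W$ preserves the weight at each
fixed point. A refinement of an unbalanced partition is unbalanced, so Lemma \ref{lem:test}
shows that only balanced $\pi$ occur in $W$.

Balanced universal correspondences are stable under composition. Indeed, two diagonals
meet in a diagonal, with an excess class that is a monomial in the classes $\eu$, and each
of its blocks contains an index that is not forgotten by the composition. By Proposition
\ref{prop:plane} and Lemma \ref{lem:test}, $W-1$ raises degrees on every surface. Hence
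$\log W$ is defined and universal.

We now construct $\cH=\sum h_{\mu,\lambda}a_\mu a_{-\lambda}$ by induction on the weight
$n=|\lambda|=|\mu|$. Suppose that the terms $\cH_{<n}$ of smaller weight satisfy
$\log W=\fq(\cH_{<n})$ on $\Lambda^m_X$ for $m<n$. On a test surface, $\log W-\fq(\cH_{<n})$ is
a sum of operators on the tensor factors, each of which vanishes in weights less than $n$.
On $\Lambda^n_X$, its correspondences therefore vanish at $o_\pi$ whenever $\pi$ has at least
two blocks. By Lemma \ref{lem:test} they are direct images, from the small diagonal, of
series in $\kappa,\eu$. This defines the $h_{\mu,\lambda}$ of weight $n$.

Restricting from the projective to the affine plane, we see that $\eu^{-1}\cH$ is the symbol
of $\log W$. By Proposition \ref{prop:plane} this operator is skew-adjoint and vanishes at
$\kappa=0$. So $\cH$ is odd and divisible by $\kappa$.
\end{proof}

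\subsection{Classical limits} (\cite{NS,TS})\label{ss:Classical}

We work on the equivariant plane. For $f\in\IQ[[x]]$, let $I^J[f]$ and $I^M[f]$ be the symbols
of the operators that multiply $j_\lambda$, respectively $M_\lambda$, by
$$
f(a_0)-\sum_{x}\big(f(x)-f(x+\ep_1)-f(x+\ep_2)+f(x+\kappa)\big),
$$
where $x-a_0$ runs over the contents of $\lambda$. By Proposition \ref{prop:plane},
\begin{equation}\label{eq:conj}
{:}I^M[f]{:}\;=W\,{:}I^J[f]{:}\,W^{-1}.
\end{equation}
At $\eu=0$ these symbols are the Hamiltonians of the Benjamin-Ono hierarchy
(Nazarov-Sklyanin \cite{NS}) and of its discrete version (Tutiya-Shiraishi \cite{TS}). We expand
them by means of a discrete form of the Bock-Kruskal transformation \cite{BK}.

From now on we put
$$
t:=\kappa/2,\qquad c(x):=\tfrac12\coth\tfrac x2,\qquad r(x):=\tfrac1x,\qquad g:=f'',
$$
so that $\beta=c-r$. We abbreviate $g_i:=g(x_i)$, $c_{ij}:=c(x_i-x_j)$, $c'_{ij}:=c'(x_i-x_j)$, and
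similarly for other functions. Also $\partial_i:=\partial/\partial x_i$ and $s_i:=\sgn(k_i)$. Define
\begin{align*}
P(c)&:=\tfrac12|k_1|\,c_{12}(g_1-g_2),\\
Q(c)&:=\tfrac12|k_1k_3|\,\partial_2\big(g_1c_{12}c_{13}+g_2c_{21}c_{23}+g_3c_{31}c_{32}\big),
\end{align*}
and $P(r)$, $Q(r)$ in the same way. These four expressions have no poles.

\begin{proposition}\label{prop:symbols}
The coefficients of $I^M[f]$ and $I^J[f]$ are power series in $a_0,\kappa,\eu$. Modulo
$(\eu,\kappa^3)$,
\begin{align*}
I^M[f]&=\textstyle\oint f(\varphi)+t\br{P(c)}+t^2\big(\br{Q(c)}+\text{a local symbol}\big),\\
I^J[f]&=\textstyle\oint f(\varphi)+t\br{P(r)}+t^2\big(\br{Q(r)}+\text{a local symbol}\big).
\end{align*}
\end{proposition}

\begin{proof}
Through $\Psi$, the operator ${:}I^J[f]{:}$ is multiplication by an equivariant characteristic
class of $\cO^{[n]}$. With \eqref{eq:conj}, this shows that each coefficient of the two symbols
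is symmetric in $\ep_1,\ep_2$, has a fixed power of $\eu$ as denominator, and depends
continuously on $f$. For $f=x^d$, the symbol $I^J[f]$ is homogeneous of degree $d$ in the $a_k$
and $\ep_i$, and it is the lowest part of $I^M[f]$. Passing to lowest parts replaces $c$ by $r$. So it
is enough to treat $I^M$. The functions $e^{dx}$, $d\geq1$, span a dense subspace of $\IQ[[x]]$,
so we may take for $f$ their generating series $\ell(x):=\log(1-ve^x)$.

Put $\mathcal D(v):={:}\det(1-vL){:}$. By Proposition \ref{prop:Shiraishi},
${:}I^M[\ell]{:}=\log\mathcal D(v)-\log\mathcal D(q_2v)$, as both sides have the same eigenvalues.
Thus $I^M[\ell]$ has no pole along $\ep_1=0$, and by symmetry it has none at all.

Now set $\ep_1=0$, so that $q_2=e^\kappa$ and symbols multiply. Deleting the first row and column
of $L$ gives $q_2L$. By Cramer's rule, the entry $(0,0)$ of $(1-vL)^{-1}$ is therefore
$\exp(-I^M[\ell])$. View the first column of this matrix as a series $y(z)$ in non-negative
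powers of $z$. We can write
$$
y(z)=\exp(-u_0-u_+),\qquad y(z)-ve^{\psi}y(q_2z)=\exp(u_-),
$$
where $u_0=I^M[\ell]$, and $u_+$, $u_-$ involve only positive, respectively negative, powers of $z$.
Dividing the second equation by the first, we find that $u:=u_-+u_0+u_+$ satisfies
$$
u=\ell\big(\psi-(e^{\kappa D}-1)u_+\big).
$$

Here $\psi=\varphi+\frac\kappa4|D|\varphi+\frac{5\kappa^2}{96}D^2\varphi+\cdots$ and
$Du_+=\frac12(|D|+D)u$. Put $m(x):=\ell(x)-x/2$ and evaluate $\ell$, $m$ and their derivatives at
$\varphi$. Then $u=\ell(\varphi+\kappa\rho_1+\kappa^2\rho_2+\cdots)$ with
$$
\rho_1=-\tfrac12|D|m-\tfrac12D\ell,\qquad
\rho_2=\tfrac5{96}D^2\varphi-\tfrac14(|D|+D)(D\ell+2\ell'\rho_1).
$$
Write $\partial:=\sum_i\partial_i$. The coefficient of $\kappa$ in $u_0$ is
$$
\textstyle\oint\ell'\rho_1=-\frac12\oint\ell'\,|D|m=-\frac14\br{|k_1|\,\partial(m'_1m'_2)}.
$$
The coefficient of $\kappa^2$ is $\oint(\ell'\rho_2+\frac12\ell''\rho_1^2)$. Its terms containing $D$
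twice are local, after integration by parts. Those containing $D$ once and $|D|$ once are odd and
all the others are even. The odd terms add up to zero, because the operator is self-adjoint by
\eqref{eq:norm}. There remains
$$
\textstyle\frac14\oint(|D|\ell')\,\ell'\,(|D|m)+\frac18\oint(|D|m)\,\ell''\,(|D|m).
$$
The constants $\ell'(0)$ and $\ell''(0)$ in the middle factors contribute local symbols, since
$|D|^2=D^2$. The rest is
$$
\tfrac18\br{|k_1k_3|(2m_1''m_2''m_3'+m_1'm_2'''m_3')}
=\tfrac18\br{|k_1k_3|\,\partial_2\partial(m_1'm_2'm_3')}.
$$
Finally $m'(x)=c(x+\log v)$, and the addition formula for $\coth$ gives
$$
m_1'm_2'=\tfrac14-c_{12}(m_1'-m_2'),\qquad
m_1'm_2'm_3'=m_1'c_{12}c_{13}+m_2'c_{21}c_{23}+m_3'c_{31}c_{32}.
$$
Since $\partial c_{ij}=0$ and $m''=g$, the formula follows.
\end{proof}

\section{Comparison of the correspondences}

\subsection{Chern character problem}\text{}\label{ss:Chern}

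The series \eqref{eq:H} is $H=tH_1+t^2H_2$ at $a_0=0$, where
$$
H_1:=\tfrac12\br{s_1\beta_{12}},\qquad H_2:=\br{|k_1|s_3\,G},\qquad G=G(x_1-x_2,x_2-x_3).
$$
Both symbols are odd.

\begin{theorem}\label{th:series}
We have $\cH\equiv H$ modulo $(\kappa^3,\kappa\eu)$.
\end{theorem}

\begin{proof}
As $\kappa$ divides $\cH$, we may set $\eu=0$. Write $\cH=t\cH_1+t^2\cH_2+\cdots$, and expand
$I^M[f]=I_0+tI_1^M+t^2I_2^M+\cdots$ and $I^J[f]$ likewise. By \eqref{eq:conj} and
\S\ref{ss:Poisson}, $I^M[f]=\exp(\{\cH,-\})I^J[f]$. So the pair $(F_1,F_2)=(\cH_1,\cH_2)$ satisfies,
for all $f$,
\begin{align}
I_1^M-I_1^J&=\{F_1,I_0\},\label{eq:first}\\
I_2^M-I_2^J&=\{F_2,I_0\}+\tfrac12\{F_1,I_1^M+I_1^J\}.\label{eq:second}
\end{align}

\begin{lemma}\label{lem:solution}
The pair $(H_1,H_2)$ satisfies \eqref{eq:first} and \eqref{eq:second}.
\end{lemma}

\begin{proof}[Proof of the lemma]
We have $I_0=f(0)+w_0(f')$. By \eqref{eq:bracket},
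$$
\{\br F,I_0\}=\br{EF},\qquad E:=\textstyle\sum_ik_ig_i .
$$
This gives \eqref{eq:first}. Put $b:=c+r$. In the bracket $\{H_1,I_1^M+I_1^J\}$ the four ways of
pairing two indices contribute equally, and the central terms of \eqref{eq:bracket} are local.
Up to a local symbol this bracket is therefore $\br C$, with
$$
C:=s_1s_3\Big(k_1k_3\,\beta_{12}b_{32}\,g_2'
+k_3(g_3-g_2)\big(k_1\beta_{12}b'_{23}-k_3\beta'_{12}b_{32}\big)\Big).
$$
We must compare $\Xi:=Q(c)-Q(r)-\frac12C$ with $E|k_1|s_3G$. Write $F\approx F'$ if $F$ and $F'$ have
the same symmetrization in the three pairs $(k_i,x_i)$, on $k_1+k_2+k_3=0$. Poles are allowed in
intermediate steps.

The sum $c_{12}c_{13}+c_{21}c_{23}+c_{31}c_{32}$ is constant. Using the exchange $1\leftrightarrow3$, we get
$$
Q(c)\approx|k_1k_3|\big(\tfrac12c_{12}c_{32}\,g_2'+(g_3-g_2)c_{13}c'_{23}\big),
$$
and the same for $r$. The coefficient of $g_2'$ in $\Xi$ is then
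$\frac12|k_1k_3|(r_{12}c_{32}-c_{12}r_{32})$, which is antisymmetric in $1,3$. Hence
$$
\Xi\approx s_1s_3k_3(g_3-g_2)\Big(k_1\big(c_{13}c'_{23}-r_{13}r'_{23}-\tfrac12\beta_{12}b'_{23}\big)
+\tfrac12k_3\beta'_{12}b_{32}\Big).
$$
Since $E=k_1(g_1-g_2)+k_3(g_3-g_2)$, we also have
$$
\tfrac12E|k_1|s_3\,b_{12}\beta'_{23}\approx
s_1s_3k_3(g_3-g_2)\Big(\tfrac12k_1b_{12}\beta'_{23}+\tfrac12k_3\beta'_{12}b_{32}\Big).
$$
Subtracting gives
\begin{equation}\label{eq:step}
\Xi\approx\tfrac12E|k_1|s_3\,b_{12}\beta'_{23}-|k_1k_3|(g_3-g_2)\,T,
\end{equation}
where
$$
T:=c'_{23}(c_{31}+c_{12})-r'_{23}(r_{31}+r_{12})
=\prod\frac1{2\sinh\frac{x_i-x_j}2}-\prod\frac1{x_i-x_j}
$$
and the products are over $(i,j)=(1,2),(2,3),(3,1)$. In particular $T$ is alternating, so
$T=c'_{12}(\beta_{23}+\beta_{31})+\beta'_{12}(r_{23}+r_{31})$. Averaging this expression shows that $T$ is
the sum of the three cyclic permutations of
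$$
\theta:=\tfrac13\big(c'_{12}(\beta_{23}+\beta_{31})+r_{12}(\beta'_{23}+\beta'_{31})\big).
$$
The function $\theta$ is antisymmetric in $1,2$, its only pole is a simple one along $x_1=x_2$, and
by definition $G=\frac12b_{12}\beta'_{23}-\theta$.

Let $\Sigma$ be the sum of the cyclic permutations of $|k_1k_2|(g_1-g_2)$. Unless all $k_i$ vanish,
$s_1s_2+s_2s_3+s_3s_1=-1$. Comparing the coefficients of the $g_i$ then gives
$$
\Sigma=E\,s_3(|k_1|-|k_2|)-k_1k_2(g_1-g_2).
$$
Consequently
$$
|k_1k_3|(g_3-g_2)T\approx\tfrac12|k_1k_3|(g_3-g_1)T\approx\tfrac12\Sigma\,\theta
\approx E|k_1|s_3\,\theta-\tfrac12k_1k_2(g_1-g_2)\theta ,
$$
and \eqref{eq:step} becomes
$$
\Xi\approx E|k_1|s_3\,G+\tfrac12k_1k_2(g_1-g_2)\theta .
$$
All three terms are power series, and the last one gives a local symbol. By Proposition
\ref{prop:symbols}, the two sides of \eqref{eq:second} for $(H_1,H_2)$ thus differ by some
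$\oint h(\varphi)(D\varphi)^2$.

To see that $h=0$, count degrees in the variables $a_k$ with $k\neq0$. A symbol has no linear term,
and an odd symbol has order at least $3$. So the right side of \eqref{eq:second} has order at least
$3$ for any odd pair $(F_1,F_2)$. The left side has too, since \eqref{eq:second} holds for
$(\cH_1,\cH_2)$. But the quadratic part of $\oint h(\varphi)(D\varphi)^2$ is
$-h(a_0)\sum_kk^2a_ka_{-k}$. Hence $h=0$.
\end{proof}

We now set $a_0=0$. The next lemma uses a monodromy argument familiar from the Laurent
polynomial moment problem \cite{PPZ}.

\begin{lemma}\label{lem:unique}
An odd symbol $F$ over $\IQ$ such that $\{F,\oint\varphi^d\}=0$ for all $d$ is zero.
\end{lemma}

\begin{proof}[Proof of the lemma]
We may assume $F$ homogeneous of degree $m\geq3$. Fix $N\geq m$ and evaluate on the complex Laurent
polynomials $\varphi=\sum_{0<|k|\leq N}a_kz^k$. The gradient
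$\chi(z):=\sum_{k\neq0}(\partial F/\partial a_k)z^{-k}$ is a Laurent polynomial with poles of order at
most $(m-1)N$. The hypothesis says that $\oint\chi\,\varphi^dD\varphi=0$ for all $d\geq0$. So for large
$|u|$ the integral of $\chi\,d\varphi/(\varphi-u)$ over the unit circle vanishes. The residue at $0$ is a
polynomial in $u$. Therefore the sum of the values of $\chi$ at the $N$ small roots of $\varphi=u$ is a
polynomial in $u$.

For general $\varphi$, the critical points in $\IC^*$ are non-degenerate and have distinct values. The
monodromy group of the $2N$ roots is then transitive and generated by transpositions, so it is $S_{2N}$.
Thus $\chi$ has the same sum over any $N$ roots, and is constant on the fibres of $\varphi$. It follows that
$\chi$ is a polynomial in $\varphi$ of degree less than $m$.

This means that $dF$ lies in the span of the differentials of the functions $P_d:=\oint\varphi^d$,
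$2\leq d\leq m$. So there is a non-trivial polynomial relation $\sum_iU_i(P_2,\ldots,P_m)F^i=0$. If $F$ is
not zero on our space of polynomials, we may assume $U_0\neq0$. Restrict to the subspace
$\varphi(z)=\varphi(1/z)$, where the odd function $F$ vanishes. There $U_0(P_2,\ldots,P_m)=0$. But the
differentials of $P_2,\ldots,P_m$ on this subspace are independent at $\varphi=z+1/z$, a contradiction.
As $N$ is arbitrary, $F=0$.
\end{proof}

By \eqref{eq:first} and Lemma \ref{lem:solution}, Lemma \ref{lem:unique} applies to $\cH_1-H_1$, so
$\cH_1=H_1$. By \eqref{eq:second} it then applies to $\cH_2-H_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
If $X$ is projective, $\kappa^3=\kappa\eu=0$ in $A^*(X)$. Theorems \ref{th:universal} and \ref{th:series}
give $W=e^{\fq(H)}$, and \eqref{eq:W} is the required formula. In general, choose a smooth projective
compactification $\overline X$. Both sides commute with the restriction
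$\Lambda^n_{\overline X}\to\Lambda^n_X$, which is surjective.
\end{proof}

\subsection{Conclusion}\text{}\label{ss:Conclusion}

$\bullet$ We first deduce the statements on filtrations.

\begin{proof}[Proof of Theorem \ref{th:filtration}]
The operator $\fq(H)$ raises degrees, and $\omega$ and the $\sigma_k$ have constant term $1$. This gives (1).
The Chern character identifies the topological filtration with the filtration by
$\bigoplus_{i\geq d}A^i(\hilb)$ \cite[Example 15.2.16]{F}, so (2) follows from (1). The map in (3) is
$\Psi e^{-\fq(H)}$, which is $\Psi$ if $\kappa=0$. Conversely, by \eqref{eq:terms} below, the part of degree $2$
of $e^{-\fq(H)}p_{(1^n)}(1)$ is
$$
-\tfrac{n(n-1)}{48}\,p_{(2,1^{n-2})}(\kappa\boxtimes1\boxtimes\cdots\boxtimes1),
$$
which vanishes only if $\kappa=0$.
\end{proof}

$\bullet$ The coefficients of $H$ can be read off from \eqref{eq:H}. For $m$ odd, the coefficient of
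$\kappa\,a_{k_1}\cdots a_{k_m}$, where $\sum k_i=0$, is
$$
\frac1{|\Aut(k_1,\ldots,k_m)|}\cdot\frac{B_{m-1}}{2(m-1)}\sum_{I}(-1)^{|I|},
$$
the sum being over the subsets $I\subset\{1,\ldots,m\}$ with $\sum_{i\in I}k_i>0$. The monomials of even
length come with $\kappa^2$, and $G(x,y)=(11x+6y)/1440+\cdots$. The terms needed for $n\leq3$ are
\begin{equation}\label{eq:terms}
\frac\kappa{48}a_2a_{-1}^2+\frac\kappa{24}a_3a_{-2}a_{-1}-\frac\kappa{720}a_2a_1a_{-1}^3
-\frac{\kappa^2}{960}a_3a_{-1}^3-(a_k\leftrightarrow a_{-k}).
\end{equation}
Here is an independent check. At $\ep_2=0$, the identity $(M_{(n)},Wp_\mu)=\nu_{(n)}(j_{(n)},p_\mu)$ for
$n\leq3$ gives the coefficients of $a_2a_{-1}^2$, $a_3a_{-2}a_{-1}$ and $a_3a_{-1}^3$ in $\cH$. They are
$$
\frac U{2\kappa},\qquad\frac V{2\kappa},\qquad\frac{2V-4U-UV}{12\kappa^2},\qquad\text{where }
U=\frac{\sigma_2}{\sigma_1^2}-1,\quad V=\frac{\sigma_3}{\sigma_1\sigma_2}-1,
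$$
and their leading terms agree with \eqref{eq:terms}.

\smallskip
$\bullet$ For projective $X$ the equality $W=e^{\fq(H)}$ has been proved for correspondences, so it also holds
in singular cohomology. There the product by $\omega^{-1}$ can in turn be written with Nakajima operators,
using the formulas of Li-Shi \cite{LS}. Under a torus action the formula of Theorem \ref{th:main} holds with
$\cH$ in place of $H$. We have no closed expression for the further terms of $\cH$, which matter only in that setting.

\smallskip
$\bullet$ For $X=\IC^2$ we have $\kappa=\eu=0$, and the tangent bundle of $\hilb$ has the class of
$\cO^{[n]}\oplus\cO^{[n]*}$. Then $\omega=td(\cO^{[n]})$, and the terms beyond the diagonal in \cite{B} are given by
$$
ch\,\Theta(p_\lambda)=\frac{(-1)^{\age(\lambda)}}{\langle\lambda\rangle}\;td(\cO^{[n]})^{-1}\cdot\Psi(p_\lambda).
$$

\end{document}
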